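\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imaginary}{Im}
\renewcommand{\Re}{\Real}
\renewcommand{\Im}{\Imaginary}
\newcommand{\e}{\mathsf{e}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\detp}{{\det}'}

\title[Determinants on rhombic surfaces]{A universal formula for Laplacian determinants and quasi-tree sums on discrete Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an error tending to zero with the mesh, the logarithm of the weighted number of spanning trees of a discrete Riemann surface glued from rhombi. It is the sum of Kenyon's local term, two explicit terms depending only on the mesh and the cone angles, and the logarithm of the zeta-regularized determinant of the Laplacian divided by the area. The tiling needs no periodicity or symmetry, the cone angles are arbitrary real numbers at least $\pi$, and no lattice-dependent constant appears. The determinant twisted by a flat unitary line bundle obeys the same formula. Consequently the sum over homological quasi-trees, proposed by Lam, Lo and Yuen as a discrete Weil--Petersson potential, converges after an explicit renormalization to its classical counterpart for the flat metric. The proof rests on an exact solution of the $Z$-invariant massive Laplacian near a cone point.
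\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The determinant of the Laplacian is one of the basic functions on the moduli space of Riemann surfaces. For a closed hyperbolic surface with normalized period matrix $\Pi$, Zograf and Takhtajan~\cite{ZT} showed that $\log(\detp\Delta/\det\Im\Pi)$ is, up to a constant factor, a K\"ahler potential for the Weil--Petersson metric. Lam, Lo and Yuen~\cite{LLY} found that on a weighted graph embedded in a surface the same quotient counts certain subgraphs, the \emph{homological quasi-trees}. They proposed this count as a discrete version of the potential.

One would like to know whether the two quantities are related by more than analogy. Discrete period matrices converge to classical ones~\cite{BS,Gunther}. The determinant is more delicate, because its logarithm has the order of the number of edges, while the moduli are visible only in the constant term. We compute this term for the critical discrete Riemann surfaces of Mercat~\cite{Mercat}, also known as isoradial graphs.

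\begin{definition}\label{def:rhombic}
A \emph{rhombic surface} of mesh $\delta$ is a closed connected oriented surface $X$ glued edge to edge from Euclidean rhombi of side $\delta$, with vertices colored so that every side joins a black vertex to a white one. The black diagonals form a graph $G=(V,E)$. An edge $e$ has weight $\mathsf c_e=\tan\theta_e$, where $2\theta_e$ is the angle of its rhombus at the black corners.

For $0<\eta\le 1/10$, the surface is \emph{$\eta$-regular} if all angles of the rhombi are at least $\eta$, the area $|X|$ is at most $1/\eta$, and every ball of radius $\eta$ in $X$ is isometric to a ball in a Euclidean cone with angle in $[\pi,1/\eta]$. The plane counts as the cone of angle $2\pi$.
\end{definition}

Thus $X$ is flat away from finitely many cone points, which are vertices of either color. Let $\alpha_j$ be their angles. We set
\begin{gather*}
\kappa=\frac1{12}\sum_j\Big(\frac{2\pi}{\alpha_j}-\frac{\alpha_j}{2\pi}\Big),\qquad
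\Lambda(\theta)=-\int_0^\theta\log(2\sin t)\,dt,\\
F(\theta)=\frac2\pi\Big(\Lambda(\theta)+\Lambda\big(\tfrac\pi2-\theta\big)+\theta\log\tan\theta\Big),
\end{gather*}
and collect the local terms in
\begin{equation}\label{eq:N}
\mathcal N(G)=\sum_{e\in E}F(\theta_e)+2\kappa\log\frac\delta4+\chi(X)\log2 .
\end{equation}

Let $\tau(G)$ be the sum, over spanning trees of $G$, of the product of their edge weights. For a flat unitary line bundle $z$ on $X$, let $P(z)$ be the determinant of the bundle Laplacian of $G$. We write $\Delta_X$ and $\Delta_{X,z}$ for the Friedrichs Laplacians of the flat metric. Their determinants are zeta-regularized, and a prime means that the zero eigenvalue is omitted.

\begin{theorem}\label{thm:main}
Fix $\eta$. As $\delta\to0$, uniformly over all $\eta$-regular rhombic surfaces of mesh $\delta$,
\[
\log\tau(G)=\mathcal N(G)+\log\frac{\detp\Delta_X}{|X|}+o(1).
\]
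Uniformly also over all non-trivial flat unitary line bundles $z$,
\[
\log P(z)=\mathcal N(G)+\log\det\Delta_{X,z}+o(1).
\]
\end{theorem}

The tiling therefore enters only through the sum $\sum_eF(\theta_e)$. The contribution of a cone point does not depend on its color or on the arrangement of the rhombi around it. Square-tiled surfaces are dense among translation surfaces and the estimate is uniform, so the theorem applies along sequences converging to any closed Riemann surface of positive genus.

We turn to quasi-trees. Let $X$ have genus $g\ge1$ and fix a symplectic basis of $H_1(X;\Z)$. A \emph{$k$-quasi-tree} is a connected spanning subgraph $H$ whose first homology has rank $k$ and injects into $H_1(X;\Z)$. For a $k$-element set $I\subset\{1,\dots,2g\}$, let $\mathcal T_I$ be the matrix formed by the $I$-coordinates of a basis of $H_1(H;\Z)$, and put
\[
Z_I(G)=\sum_{k\text{-quasi-tree }H}(\det\mathcal T_I)^2\prod_{e\in H}\mathsf c_e .
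\]
Let $Q$ be the $2g\times2g$ matrix expressing the energy of a harmonic $1$-form on $X$ in terms of its periods.

\begin{corollary}\label{cor:qt}
With the same uniformity,
\[
\log Z_I(G)=\mathcal N(G)+\log\frac{\detp\Delta_X\cdot\det Q_{I,I}}{|X|}+o(1).
\]
In particular, for $I=\{g+1,\dots,2g\}$,
\begin{equation}\label{eq:WP}
\log Z_I(G)=\mathcal N(G)+\log\frac{\detp\Delta_X}{|X|\,\det\Im\Pi}+o(1).
\end{equation}
\end{corollary}

The left side of~\eqref{eq:WP} is the discrete potential of~\cite{LLY}. The second term on the right is the Zograf--Takhtajan expression for the flat metric. By the conical Polyakov formula~\cite{Kalvin}, it differs from the expression for the hyperbolic metric by an explicit Liouville action and a constant depending on the angles.

This correction cannot be dropped. If the metric is $|\omega|^2$ for a holomorphic $1$-form $\omega$ with simple zeros, Kokotov and Korotkin~\cite{KoKo} proved that $\detp\Delta_X=C_g\,|X|\det\Im\Pi\,|\tau_B|^2$. Here $\tau_B$ is the Bergman tau function, which depends holomorphically on $(X,\omega)$. In this case $\kappa=-(g-1)/4$, and we obtain a combinatorial formula for $|\tau_B|$.

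\begin{corollary}\label{cor:tau}
For such metrics, $g\geq2$ and $I=\{g+1,\dots,2g\}$, there is a constant $c_g$ with
\[
\log Z_I(G)=\sum_{e\in E}F(\theta_e)-\frac{g-1}2\log\delta+\log|\tau_B(X,\omega)|^2+c_g+o(1).
\]
\end{corollary}

Expansions of this kind go back to Duplantier and David~\cite{DD}, who treated rectangles and tori in the square lattice. Kenyon~\cite{Ken00} treated rectilinear polygons; see also~\cite{CJK,Greenblatt}. The closest results are those of Finski~\cite{Finski} on square-tiled surfaces, and of Izyurov and Khristoforov~\cite{IK} on surfaces glued from squares or equilateral triangles and discretized by a periodic lattice with enough symmetries. These settings contain countably many conformal structures, and the expansions involve lattice-dependent constants attached to the cone points. Both papers allow boundaries, which we do not treat. We also exclude cone angles smaller than $\pi$.

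For isoradial graphs, the leading term $\sum_eF(\theta_e)$ was found by Kenyon~\cite{Ken02} in the periodic case. David and Scott~\cite{DS} studied variations of the determinant under perturbations of planar isoradial triangulations. Limits of ratios of twisted determinants on a fixed sequence of graphs appear in~\cite{KaKe}; in such ratios all local terms cancel.

Our proof deforms the Laplacian to the massive operator of Boutillier, de Tili\`ere and Raschel~\cite{BdTR}. That operator, its exponential functions, and the local formulas for its Green's function and free energy in the plane are theirs. The main new step is an exact formula for the Green's function on an arbitrary rhombic cone, together with the exact evaluation of the contribution of the cone to the determinant. The formula is a lattice form of the Sommerfeld--Carslaw construction~\cite{Carslaw}. The shape of the answer is suggested by Baxter's corner transfer matrices~\cite{Baxter} and their use by Cardy and Peschel~\cite{CP}. The decomposition into sectors in Lemma~\ref{lem:sector} is a quantitative version of one in~\cite{BMS}.

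\subsection*{Organization of the paper}
Section~\ref{sec:background} contains the facts we need about determinants and elliptic functions. Section~\ref{sec:massive} introduces the massive Laplacian and its modes around a cone point, and Section~\ref{sec:green} constructs the Green's function of a cone. In Section~\ref{sec:local} we write the massive determinant as a sum of local terms. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}. Section~\ref{sec:examples} checks the constants on an example and describes some non-periodic tilings.

\section{Background}\label{sec:background}

\subsection{Notation and conventions}
All surfaces are $\eta$-regular and $\delta$ is small in terms of $\eta$. The letters $C,c$ denote positive constants depending only on $\eta$, and may change from line to line. We treat the trivial bundle and the bundles $z$ together, and omit $z$ from the notation. Local computations are made in a flat unitary trivialization. We write $\Delta_G$ for the graph Laplacian, and
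\[
\m_x=\frac{\delta^2}2\sum_{e\ni x}\sin2\theta_e
\]
for the area of the dual face at $x\in V$, so that $\sum_x\m_x=|X|$.

\subsection{Determinants}
We use two published results. The first is the heat trace expansion on a flat surface with cone points~\cite{Cheeger,Kokotov}:
\begin{equation}\label{eq:heat}
\tr e^{-t\Delta_X}=\frac{|X|}{4\pi t}+\kappa+O(e^{-c/t}),\qquad0<t\le1 .
\end{equation}
The remainder comes only from comparing the heat kernel with that of a cone on balls of radius $\eta$. It is therefore uniform in $X$ and in the bundle.

The second is Kenyon's formula~\cite{Ken02}. For a doubly periodic rhombic tiling of the plane, let $G_n$ be the quotient by $n$ times the period lattice. Then $n^{-2}\log\tau(G_n)\to\sum_{e\in E(G_1)}F(\theta_e)$.

For $s>0$, put
\begin{equation}\label{eq:Psi}
\Psi_X(s)=\dim\ker\Delta_X\cdot\log\frac s2+\sum_{\lambda>0}\log\frac{(\lambda+s)^2}{\lambda(\lambda+2s)},
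\end{equation}
where $\lambda$ runs over the eigenvalues of $\Delta_X$.

\begin{lemma}\label{lem:cont}
For $s\ge1$,
\[
\log\detp\Delta_X+\Psi_X(s)=\frac{s|X|}{2\pi}\log2+\kappa\log\frac s2+O(e^{-c\sqrt s}).
\]
\end{lemma}

\begin{proof}
The series $\sum_{\lambda>0}\big(2(\lambda+s)^{-w}-(\lambda+2s)^{-w}-\lambda^{-w}\big)$ converges absolutely near $w=0$. Hence the left side equals $2\log\det(\Delta_X+s)-\log\det(\Delta_X+2s)$. The Mellin transform of~\eqref{eq:heat} gives
\[
\log\det(\Delta_X+s)=\frac{s|X|}{4\pi}(1-\log s)+\kappa\log s+O(e^{-c\sqrt s}).\qedhere
\]
\end{proof}

\subsection{Elliptic functions}
For a parameter $T>0$, define
\begin{gather*}
S(u)=\tan\frac u2\prod_{n\ge1}\frac{\cosh nT-\cos u}{\cosh nT+\cos u},\qquad
\sigma=S'(0)=\frac12\prod_{n\ge1}\tanh^2\frac{nT}2,\\
A(u)=\frac1{2\sigma}\Big(\tan\frac u2+\sum_{n\ge1}\frac{2\sin u}{\cosh nT+\cos u}\Big),\qquad\gamma=\frac{\sigma T}{2\pi}.
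\end{gather*}
Equivalently, $S$ and $2\sigma A$ are the product and the sum of the functions $\tan\frac{u+inT}2$ over $n\in\Z$, taken symmetrically. Both $S$ and $A$ are odd and $2\pi$-periodic. They have simple poles on $\pi+2\pi\Z+iT\Z$, with residue $-1/\sigma$ at $\pi$. Moreover
\[
S(u+\pi)=-\frac1{S(u)},\qquad S(u+iT)=-S(u),\qquad A(u+iT)=A(u)+\frac i\sigma .
\]
We put $f=iS$ and $\tilde A(u)=A(u)-u/(2\pi\gamma)$. Then $f(u+\pi)=1/f(u)$, and $\tilde A$ is $iT$-periodic.

All the algebra below follows from the addition formula
\begin{equation}\label{eq:add}
S(u-v)S(u)S(v)=A(u)-A(v)-A(u-v).
\end{equation}
Indeed, both sides are elliptic in $u$, have residues $-1/\sigma$ at $\pi$ and $1/\sigma$ at $v+\pi$, and vanish at $u=0$.

For an $iT$-periodic function $\psi$ and $\varphi\in\mathbb R$, write $\langle\psi\rangle_\varphi=\frac1T\int_0^T\psi(\varphi+it)\,dt$. Moving the line to the right adds $2\pi/T$ times the residues crossed in one period. Moving it from $0$ to $2\pi$ gives
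\begin{equation}\label{eq:fourier}
\langle Se^{-\mu u}\rangle_0=\frac1{2\gamma\sinh\pi\mu},\qquad
\langle\tilde Ae^{-\mu u}\rangle_0=\frac1{2\gamma\sinh\pi\mu},
\end{equation}
for $\mu\in\frac{2\pi}T(\Z+\frac12)$ and for $\mu\in\frac{2\pi}T\Z\setminus\{0\}$ respectively. Also $\langle\tilde A\rangle_0=0$, since $\tilde A$ is odd.

A dot denotes $\partial/\partial T$. On a line $u=x+it$ it is taken with $x$, $t/T$ and $\mu T$ fixed. Let $d(t)=\sum_{n\in\Z}\sech(t+nT)$.

\begin{lemma}\label{lem:est}
Let $u=x+it$ with $0\le t\le T$.
\begin{enumerate}
\item If $|x|\le\pi/2$, then $|f(u)|\le\exp(-d(t)\cos x)$.
\item $|\dot f(u)|\le C(1+1/T)\,d(t)\,|f(u)|$ away from the poles.
\item If $T\ge1$, $\frac12\le t\le T-\frac12$ and $a,b$ are real, then $A(u-a)-A(u-b)$ and its $T$-derivative are $O(d(t))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_n=t+nT$. For (1), use
\[
\Big|\tan\frac{x+iy}2\Big|^2=\frac{\cosh y-\cos x}{\cosh y+\cos x}\le\exp\Big(-\frac{2\cos x}{\cosh y}\Big).
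\]
For (2), the $n$th factor of $f$ has logarithmic derivative $iy_n/(T\sin(x+iy_n))$, of modulus at most $|y_n|/(T\sinh|y_n|)$. For (3), the $n$th term of the difference of the two series is $O(e^{-|y_n|})$, and its derivative is $O(|y_n|e^{-|y_n|}/T)$.
\end{proof}

\section{Massive Laplacians}\label{sec:massive}

In this section we introduce a family of operators which connects a diagonal matrix to $\Delta_G$. We then construct harmonic functions for these operators around a cone point.

\subsection{The operator}
Put $A_e=A(2\theta_e)$ and $S_e=S(2\theta_e)$, and define
\[
(\Delta_T\psi)(x)=\sum_{e=xx'}\big(A_e\psi(x)-S_e\psi(x')\big).
\]
Up to a constant factor, this is the operator of~\cite{BdTR}. For $0<u<\pi$ the defining formulas give $0<S(u)\le\tan(u/2)/(2\sigma)<A(u)$. So $\Delta_T$ is positive definite and satisfies the maximum principle.

If $b-a=2\theta_e$, then~\eqref{eq:add} gives
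\begin{equation}\label{eq:rhombus}
A_e-S_e\,f(u-a)f(u-b)=A(u-a)-A(u-b).
\end{equation}
Let $h_e=\langle f(u-\theta_e)f(u+\theta_e)\rangle_0$, so that $|h_e|\le1$. Averaging~\eqref{eq:rhombus} yields
\begin{equation}\label{eq:h}
A_e-S_eh_e=\frac{\theta_e}{\pi\gamma}.
\end{equation}

We need the behavior at both ends of the family. For $T\ge1$ and $q=e^{-T}$,
\begin{equation}\label{eq:largeT}
S_e=\mathsf c_e(1-4q\cos2\theta_e)+O(q^2),\quad A_e-S_e=8q\sin2\theta_e+O(q^2),\quad\sigma=\tfrac12+O(q),
\end{equation}
and these expansions can be differentiated in $T$. For $T\le1$, consider the product formula for $2\sigma S_e/\mathsf c_e$. Every factor is at most $1$, and those with $nT\le1$ are at most $1-c$. Hence $\gamma S_e\le Ce^{-c/T}$. If $\alpha_x$ denotes the total angle at $x$, then~\eqref{eq:h} shows that
\begin{equation}\label{eq:smallT}
\gamma\Delta_T\longrightarrow\operatorname{diag}(\alpha_x/2\pi)\qquad(T\to0).
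\end{equation}

Lemma~\ref{lem:est} gives $\dot h_e=O(T^{-2})$ for $T\le1$, so we may define
\[
F(\theta_e,T)=-\frac{2\theta_e}\pi\log\gamma+2\int_0^T\gamma S_e\dot h_e\,dT .
\]
By~\eqref{eq:h},
\begin{equation}\label{eq:Fdot}
\dot F(\theta_e,T)=2\gamma(\dot A_e-\dot S_eh_e)=2\gamma S_e\,\partial_T\Big(\frac{A_e}{S_e}\Big)+\frac{2\theta_e}\pi\,\frac{\dot S_e}{S_e}.
\end{equation}
Substituting~\eqref{eq:largeT} and integrating, we find continuous functions $F_\infty$ and $F_1$ on $(0,\pi/2)$ such that
\begin{equation}\label{eq:Fexp}
F(\theta_e,T)=F_\infty(\theta_e)+\frac4\pi Tq\sin2\theta_e+qF_1(\theta_e)+O(Tq^2).
\end{equation}

The inverse correlation length of $\Delta_T$ is comparable to
\[
\nu=\frac1{\delta\sinh(T/2)} .
\]
We always assume $\nu\ge\nu_0$, where $\nu_0$ is large in terms of $\eta$. We have $d(t)\ge c\delta\nu$. If $T\ge1$ and $0\le t\le T$, then moreover $d(t)\ge c\delta\nu\cosh(t-T/2)$, and so for $n\ge1$
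\begin{equation}\label{eq:int}
\int_0^Te^{-cn\,d(t)}\,dt\le C\Big(1+\log_+\frac1{n\delta\nu}\Big)e^{-cn\delta\nu}.
\end{equation}

We write out estimates only for $T\ge1$. For $T\le1$, the quantities $\gamma^{\pm1},A_e,S_e$ and their derivatives are at most $Ce^{C/T}$. The same estimates then hold with an extra factor $\delta^{-C}e^{C/T}$. In that range $\nu\ge c/(\delta T)$, so this factor is absorbed by $e^{-c\nu}$ after decreasing $c$.

\subsection{Monotone paths}
Fix a vertex $o$ and a radius $r_0\ge c$. Assume that the ball of radius $r_0$ about $o$ is isometric to a ball about the apex of a cone of angle $\alpha\ge\pi$. The case $\alpha=2\pi$ is included.

We pass to the universal cover of the punctured ball and add $o$ back. On this cover the polar angle is real-valued, and ``left'' refers to increasing polar angle. We write $x^+$ for the rotation of $x$ by $\alpha$, and $|x|$ for the distance to $o$. Only vertices with $|x|\le\varepsilon r_0$ are considered, where $\varepsilon$ is small in terms of $\eta$. Paths are continued until they leave the ball.

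Let
\[
I_\varphi=\big[\varphi-\tfrac\pi2+\tfrac\eta4,\ \varphi+\tfrac\pi2-\tfrac\eta4\big].
\]
A \emph{$\varphi$-path} is a path of sides of rhombi whose directions lie in $I_\varphi$ modulo $2\pi$. If it starts at $o$, we require the polar angle of its first side to lie in $I_\varphi$. It then stays in the convex sector of polar angles $I_\varphi$, and each step advances at least $\delta\sin(\eta/4)$ in direction $\varphi$.

At any vertex, every closed interval of length $\pi-\eta$ contains the direction of a side. So there are $\varphi$-paths $R_\varphi$ and $L_\varphi$ from $o$ which always take the smallest and the largest available direction. Every $\varphi$-path from $o$ lies in the closed region $U_\varphi$ between them.

\begin{lemma}\label{lem:sector}
Every vertex of $U_\varphi$ is the end of a $\varphi$-path from $o$. Every rhombus lies in some $U_\psi$. If it lies to the left of a $\varphi$-path from $o$ and to the right of a $\varphi'$-path from $o$, with $\varphi\le\varphi'$, then we can take $\psi\in[\varphi,\varphi']$.
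\end{lemma}

\begin{proof}
From a vertex of $U_\varphi$, follow a $\varphi$-path backwards. Its height in direction $\varphi$ decreases by a fixed amount at each step, so it meets $R_\varphi$ or $L_\varphi$. This proves the first claim.

If $\varphi\le\varphi'\le\varphi+\eta/2$, then $I_\varphi\cap I_{\varphi'}$ has length at least $\pi-\eta$. Hence $R_{\varphi'}$ is a $\varphi$-path and $L_\varphi$ is a $\varphi'$-path. In particular $R_\varphi$ and $L_\varphi$ move to the left as $\varphi$ increases.

Given a rhombus, take the largest $\psi\in\frac\eta2\Z$ such that it lies to the left of $R_\psi$. It lies to the right of $R_{\psi+\eta/2}\subset U_\psi$, and hence in $U_\psi$. Finally, the parameters $\psi$ for which it lies to the left of $R_\psi$ form a left half-line containing $\varphi$. Those for which it lies to the right of $L_\psi$ form a right half-line containing $\varphi'$. The half-lines meet, so they meet within $[\varphi,\varphi']$.
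\end{proof}

\subsection{Exponentials and modes}
For a vertex $x$ of either color, define
\[
\e_x(u)=\prod_jf(u-a_j),
\]
where the $a_j$ are the directions of the sides of a path from $o$ to $x$. Since $f(u+\pi)=1/f(u)$, this does not depend on the path. We have $\e_x(u\pm\pi)=1/\e_x(u)$ and $\e_{x^+}(u)=\e_x(u-\alpha)$.

Let $x\in U_\varphi$, and let $n(x)$ be the number of steps of a $\varphi$-path from $o$ to $x$. This is the number of zeros of $\e_x$ in a period rectangle, so it depends only on $x$. It is comparable to $|x|/\delta$ and changes by one along each side. The function $\e_x$ is holomorphic in the strip
\begin{equation}\label{eq:strip}
|\Re u-\varphi|<\tfrac\pi2+\tfrac\eta4 ,
\end{equation}
and Lemma~\ref{lem:est} gives
\begin{equation}\label{eq:decay}
|\e_x(u)|\le e^{-c\,n(x)\,d(\Im u)}\qquad\text{for }|\Re u-\varphi|\le\eta/8 .
\end{equation}
For $x\ne o$, the strips~\eqref{eq:strip} for the different choices of $\varphi$ all contain the line on which $\Re u$ is the polar angle of $x$. We call their union the \emph{strip of $x$}.

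From now on $\mu$ ranges over $\frac{2\pi}T\Z$ if $o$ is black, and over $\frac{2\pi}T(\Z+\frac12)$ if $o$ is white. For a black vertex $x$, we expand in its strip:
\[
\e_x(u)=\sum_\mu K_\mu(x)e^{\mu u},\qquad K_\mu(x)=\langle\e_xe^{-\mu u}\rangle_\varphi .
\]
Then $K_\mu(x^+)=e^{-\mu\alpha}K_\mu(x)$. If $o$ is black, $K_\mu(o)$ equals $1$ for $\mu=0$ and vanishes otherwise.

Moving the line of integration gives two bounds for $x\in U_\varphi\setminus\{o\}$:
\begin{align}
|K_\mu(x)|&\le C_{x,T}\,e^{-\mu\varphi-(\pi/2+\eta/8)|\mu|},\label{eq:K1}\\
|K_\mu(x)|&\le CT^{-1}\ell(x)\,e^{-c\nu|x|}\,e^{-\mu\varphi-\eta|\mu|/8}.\label{eq:K2}
\end{align}
Here $\ell(x)=1+\log_+(1/|x|)$, and we set $\ell(o)=1$. The second bound uses~\eqref{eq:decay} and~\eqref{eq:int}. Parseval's identity reads
\begin{equation}\label{eq:parseval}
\sum_\mu e^{\lambda\mu}K_\mu(x)K_{-\mu}(y)=\langle\e_x(u)\,\e_y(u-\lambda)\rangle_\psi ,
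\end{equation}
provided $\psi$ lies in the strip of $x$ and $\psi-\lambda$ in that of $y$. Finally, put
\[
\beta_\mu=\frac{2\sinh\pi\mu}{1-e^{-\alpha\mu}},\qquad\beta_0=\frac{2\pi}\alpha .
\]

\begin{lemma}\label{lem:flux}
Let $x\ne o$ be black. Then $\Delta_TK_\mu(x)=0$. Suppose that $x$ lies on a $\varphi$-path from $o$ which enters it in direction $a_-\in I_\varphi$ and leaves it in direction $a_+\in I_\varphi$. Then the rhombi at $x$ on the left of the path contribute
\begin{equation}\label{eq:Phi}
\Phi_\mu(x)=\big\langle\e_x(u)\big(A(u-a_+)-A(u-a_--\pi)\big)e^{-\mu u}\big\rangle_\varphi
\end{equation}
to $\Delta_TK_\mu(x)$, and the integrand is holomorphic in~\eqref{eq:strip}.

If $o$ is black and $a$ is the polar angle of a side at $o$, then the rhombi at $o$ between the angles $a$ and $a+\alpha$ contribute $e^{-\mu a}/(\gamma\beta_\mu)$.
\end{lemma}

\begin{proof}
Consider a side $xw$ of direction $a$. Every pole of $\e_x(u)\tilde A(u-a)$ is a pole of $\e_x$ or of $\e_w=\e_xf(u-a)$. So
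\[
j(a)=\langle\e_x(u)\tilde A(u-a)e^{-\mu u}\rangle_\psi
\]
has the same value for all $\psi$ with $x,w\in U_\psi$. By Lemma~\ref{lem:sector} and~\eqref{eq:rhombus}, a rhombus at $x$ with sides of directions $a<b$ contributes
\[
j(a)-j(b)+\frac{b-a}{2\pi\gamma}K_\mu(x).
\]
These terms telescope. A full turn gives zero, since $j(a+2\pi)=j(a)+K_\mu(x)/\gamma$. The turn from $a_+$ to $a_-+\pi$ gives~\eqref{eq:Phi}. The only possible pole in~\eqref{eq:strip} is at $a_-$ modulo $iT$, and it is cancelled by a zero of $\e_x$. At $o$ we have $j(a)=e^{-\mu a}\langle\tilde Ae^{-\mu u}\rangle_0$, and the last claim follows from~\eqref{eq:fourier}.
\end{proof}

\section{The Green's function of a cone}\label{sec:green}

We keep the local setting of the previous section. Fix a black vertex $y$ and a $\varphi$-path $\p$ from $o$ through $y$. Since $\alpha\ge\pi$, the paths $\p$ and $\p^+$ meet only at $o$. The closed region $W$ between them is a copy of the cone cut along $\p$. For a black vertex $x\in W$, define
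\begin{equation}\label{eq:Gamma}
\Gamma(x,y)=\gamma\sum_\mu\beta_\mu K_\mu(x)K_{-\mu}(y).
\end{equation}
By Lemma~\ref{lem:sector}, $x\in U_\psi$ for some $\psi\in[\varphi,\varphi+\alpha]$. The series therefore converges absolutely by~\eqref{eq:K1}.

\begin{proposition}\label{prop:green}
The function $\Gamma(\cdot,y)$ descends to the cone, and $\Delta_T\Gamma(\cdot,y)$ is the indicator function of $y$.
\end{proposition}

\begin{proof}
Away from $\p$ and $\p^+$ every term is harmonic. Let $x\ne o$ be a black vertex of $\p$. Since $\beta_\mu(1-e^{-\alpha\mu})=e^{\pi\mu}-e^{-\pi\mu}$, identity~\eqref{eq:parseval} gives
\[
\Gamma(x,y)-\Gamma(x^+,y)=\gamma\big(\langle\e_x/\e_y\rangle_{\varphi+\pi/2}-\langle\e_x/\e_y\rangle_{\varphi-\pi/2}\big).
\]
The function $\e_x/\e_y$ is elliptic. Modulo periods, its poles all lie between the two lines if $x$ precedes $y$ on $\p$, and none lies there otherwise. In both cases the residues between the lines add up to zero. So $\Gamma(\cdot,y)$ descends to the cone.

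The rhombi at $x$ in the cone are those on the left of $\p$ at $x$ and those on the right of $\p^+$ at $x^+$. By Lemma~\ref{lem:flux}, together they contribute $(1-e^{-\alpha\mu})\Phi_\mu(x)$ for the mode $K_\mu$. Parseval's identity now gives
\begin{gather*}
\Delta_T\Gamma(x,y)=\gamma\big(\langle\xi\rangle_{\varphi+\pi/2}-\langle\xi\rangle_{\varphi-\pi/2}\big),\\
\xi=\frac{\e_x}{\e_y}\big(A(u-a_+)-A(u-a_--\pi)\big).
\end{gather*}
The function $\xi$ is elliptic, and there are three cases.
\begin{itemize}
\item If $x$ follows $y$, then $\e_x/\e_y$ vanishes at $a_-$, and $\xi$ has no pole between the lines.
\item If $x$ precedes $y$, then $\e_x/\e_y$ vanishes at $a_++\pi$, and all poles of $\xi$ lie between the lines.
\item If $x=y$, the only pole between the lines is $a_-$, with residue $1/\sigma$.
\end{itemize}
The result is $0$ in the first two cases and $\gamma\cdot2\pi/(\sigma T)=1$ in the third.

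Finally, suppose that $o$ is black, and let $a$ be the first direction of $\p$. By Lemma~\ref{lem:flux},
\[
\Delta_T\Gamma(o,y)=\sum_\mu e^{-\mu a}K_{-\mu}(y)=\e_y(a).
\]
This is $1$ if $y=o$ and $0$ otherwise.
\end{proof}

Put $\rho=\varepsilon r_0$, and assume from now on that $|y|\le\varepsilon\rho$.

\begin{lemma}\label{lem:far}
If $\rho/4\le|x|\le\rho$, then $|\Gamma(x,y)|\le C\ell(y)e^{-c\nu}$.
\end{lemma}

\begin{proof}
If $y=o$, then $\Gamma(x,y)=\gamma\beta_0K_0(x)$, and~\eqref{eq:K2} applies. Let $y\ne o$, and choose $D\in[0,\alpha]$ with $x\in U_{\varphi+D}$. From $\beta_\mu$ subtract $e^{\pi\mu}$ if $D<\pi$, and subtract $e^{(\alpha-\pi)\mu}$ if $\alpha-D<\pi$. Since $\alpha\ge\pi$, the remainder is $O(e^{D\mu})$ for $\mu$ of either sign. By~\eqref{eq:K2}, its contribution to~\eqref{eq:Gamma} is at most
\[
C\gamma\,T^{-2}\ell(y)e^{-c\nu}\sum_\mu e^{-\eta|\mu|/4}\le C\ell(y)e^{-c\nu}.
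\]

Suppose $D<\pi$. By~\eqref{eq:parseval}, the first subtracted term contributes $\gamma\langle\e_x/\e_y\rangle_{\varphi+\pi/2}$. The vertex $x$ lies in the region between $\p$ and $L_{\varphi+\pi}$. This region develops injectively into the plane. Its boundary, the reverse of $L_{\varphi+\pi}$ followed by $\p$, is a $\varphi$-path through $y$.

Fill the other side of this boundary with its translates by multiples of $\delta e^{i(\varphi-\pi/2)}$. We obtain a planar rhombic tiling with angles at least $\eta/4$. In it, $x$ lies between a $\varphi$-path and a $(\varphi+\pi)$-path starting at $y$. Apply Lemma~\ref{lem:sector} at $y$, with $\eta/4$ in place of $\eta$. It gives a $\psi$-path from $y$ to $x$ with $\psi\in[\varphi,\varphi+\pi]$. Hence the line $\varphi+\pi/2$ can be moved to $\psi$ without crossing a pole of $\e_x/\e_y$. There~\eqref{eq:decay} and~\eqref{eq:int} bound the contribution by $Ce^{-c\nu}$.

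The second subtracted term is the mirror image of the first, with $y^+$ in place of $y$.
\end{proof}

We now compare $\Gamma$ with the inverse $G_T$ of $\Delta_T$ on the closed surface. Put
\[
b_\mu=\beta_\mu-e^{\pi\mu}=\beta_\mu e^{-\alpha\mu}-e^{-\pi\mu}=\sinh\pi\mu\,\Big(\coth\frac{\alpha\mu}2-\coth\pi\mu\Big),
\]
with $b_0=2\pi/\alpha-1$. These numbers are bounded because $\alpha\ge\pi$, and they vanish if $\alpha=2\pi$.

\begin{proposition}\label{prop:compare}
Let $x,y$ be black corners of a rhombus $e$ in the cover, with $|y|\le\varepsilon\rho$. Put $h=1$ if $x=y$, and $h=h_e$ otherwise. Then
\[
G_T(x,y)=\gamma h+\gamma\sum_\mu b_\mu K_\mu(x)K_{-\mu}(y)+O\big(\ell(y)e^{-c\nu}\big).
\]
\end{proposition}

\begin{proof}
Choose $\varphi$ with $e\subset U_\varphi$, and a $\varphi$-path $\p$ through $y$. We first check that the two main terms add up to the value of $\Gamma(\cdot,y)$ at the image of $x$ in the cone. This is clear for $y=o$, so let $y\neq o$.

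Suppose that $e$ lies to the left of $\p$. The directions of its sides at $y$ lie between $a_+$ and $a_-+\pi$, and so are at distance less than $\pi$ from $\varphi+\pi/2$. Hence
\[
\sum_\mu e^{\pi\mu}K_\mu(x)K_{-\mu}(y)=\langle\e_x/\e_y\rangle_{\varphi+\pi/2}=h,
\]
and we use $\beta_\mu=e^{\pi\mu}+b_\mu$. If $e$ lies to the right of $\p$, we evaluate at $x^+$ and use $\beta_\mu e^{-\alpha\mu}=e^{-\pi\mu}+b_\mu$.

It remains to bound $R=G_T(\cdot,y)-\Gamma(\cdot,y)$, which is $\Delta_T$-harmonic in the ball of radius $\rho$. We use a barrier. In a Euclidean ball of radius $c\rho$ centered at a black vertex $x_0$, take the exponentials based at $x_0$ and set
\[
B(x)=\frac1{2\pi}\int_0^{2\pi}\e_x(t+iT/2)\,dt .
\]
The function $f$ is real and nowhere zero on the line $\Im u=T/2$, so the integrand is positive at black vertices. By~\eqref{eq:rhombus}, $B$ is harmonic, and $B(x_0)=1$. From~\eqref{eq:decay} and $\e_x(u+\pi)=1/\e_x(u)$ we get $B\ge ce^{c\nu}\ge2$ on the boundary of the ball. So any function which is harmonic in this ball has modulus at $x_0$ at most half of its maximum on the boundary.

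Let $M$ be the maximum of $|G_T(\cdot,y)|$ outside the ball of radius $\rho/2$, and let $M'$ be the bound of Lemma~\ref{lem:far}. The maximum principle gives $|R|\le M+M'$ in the ball of radius $\rho$. It also shows that $M$ is attained within $2\delta$ of the circle of radius $\rho/2$. There the barrier gives $|R|\le(M+M')/2$. Thus $M\le M'+(M+M')/2$. It follows that $M\le3M'$ and $|R|\le4M'$.
\end{proof}

\section{Massive determinants as sums of local terms}\label{sec:local}

To a cone point $o$ of angle $\alpha$ we attach the function
\[
C_o(T)=2\sum_{\mu>0}\Big(\log(1-e^{-\alpha\mu})-\frac\alpha{2\pi}\log(1-e^{-2\pi\mu})\Big)+C_o'(T).
\]
Here $C'_o=0$ if $o$ is white, and $C'_o=\log\frac\alpha{2\pi}-(1-\frac\alpha{2\pi})\log\gamma$ if $o$ is black. Recall that the range of $\mu$ also depends on the color.

\begin{theorem}\label{thm:massive}
If $\nu\ge\nu_0$, then
\[
\log\det\Delta_T=\sum_{e\in E}F(\theta_e,T)+\sum_oC_o(T)+O(e^{-c\nu}).
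\]
\end{theorem}

\begin{proof}
We have $|V|=\sum_e2\theta_e/\pi+\sum_{x\in V}(1-\alpha_x/2\pi)$. By~\eqref{eq:smallT}, the difference between the left side and the two sums tends to zero as $T\to0$. Also $|dT|\le2|d\nu|/\nu$. So it suffices to show that the derivative of this difference is $O(e^{-c\nu})$.

\smallskip\noindent\emph{Step 1: localization.}
Around each cone point, choose an integer $N$ comparable to $1/\delta$ with two properties. First, the vertices with $n(x)\le N$ lie in the range of Proposition~\ref{prop:compare}. Second, at most $C/\delta$ vertices of the cone have $n(x)\in\{N-1,N\}$. Such an $N$ exists by the pigeonhole principle. Let $\mathcal R_o$ be the set of rhombi all of whose corners satisfy $n\le N$.

Now
\[
\partial_T\log\det\Delta_T=\sum_{e=xx'}\Big(\dot A_e\big(G_T(x,x)+G_T(x',x')\big)-\dot S_e\big(G_T(x,x')+G_T(x',x)\big)\Big).
\]
For $e\in\mathcal R_o$, apply Proposition~\ref{prop:compare} with apex $o$. All other edges are at distance at least $c$ from the cone points. For them, apply it with $y$ itself as apex and $\alpha=2\pi$.

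We have $\dot A_e,\dot S_e=O(\delta^2\nu^2)$ and $\sum_y\ell(y)=O(\delta^{-2})$, so the errors add up to $O(e^{-c\nu})$. By~\eqref{eq:Fdot}, the terms $\gamma h$ give $\sum_e\dot F(\theta_e,T)$. It remains to prove, for each cone point, that
\begin{equation}\label{eq:goal}
\gamma\sum_\mu b_\mu J_\mu=\dot C_o(T)+O(e^{-c\nu}),
\end{equation}
where
\[
J_\mu=\sum_{e=xx'\in\mathcal R_o}\Big[K_\mu(x)\big(\dot A_eK_{-\mu}(x)-\dot S_eK_{-\mu}(x')\big)+(x\leftrightarrow x')\Big].
\]

\smallskip\noindent\emph{Step 2: summation by parts.}
Fix a $0$-path $\p$ from $o$, and lift $\mathcal R_o$ to the region between $\p$ and $\p^+$. Let $\mathcal D$ be the part of $\Delta_T$ coming from these lifted rhombi. It is a symmetric matrix, so
\begin{equation}\label{eq:parts}
J_\mu=\sum_x\Big(K_\mu(x)\,\partial_T(\mathcal DK_{-\mu})(x)-\dot K_{-\mu}(x)\,\mathcal DK_\mu(x)\Big).
\end{equation}
By Lemma~\ref{lem:flux}, only three kinds of vertices contribute: those with $n(x)\ge N-1$, those on $\p$ or $\p^+$, and the apex.

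\smallskip\noindent\emph{Step 3: the outer boundary.}
Let $n(x)\ge N-1$, and let $e=xx'\subset U_\psi$ with $\psi\in[0,\alpha]$. Consider the lines $|\Re u-\psi|\le\eta/8$, with $t=\Im u$. By~\eqref{eq:decay} and Lemma~\ref{lem:est}(2), the functions $\e_x$, $\e_{x'}$ and their $T$-derivatives are $O(e^{-cNd(t)})$ there.

The function $A_e\e_x-S_e\e_{x'}$ and its $T$-derivative satisfy the better bound
\[
O\big(d(t)e^{-cNd(t)}\big)=O\big(N^{-1}e^{-cNd(t)/2}\big).
\]
For $\frac12\le t\le T-\frac12$ this follows from~\eqref{eq:rhombus} and Lemma~\ref{lem:est}(3). For the other $t$ it holds because $d(t)\ge c$.

Differentiating the factor $e^{\pm\mu u}$ costs at most $C|\mu|$. As in~\eqref{eq:K2}, the pair $(x,e)$ therefore contributes
\[
O\big(N^{-1}T^{-2}e^{-c\nu}(1+|\mu|)e^{-\eta|\mu|/4}\big)
\]
to~\eqref{eq:parts}. There are $O(N)$ such pairs. Since $\gamma b_\mu=O(T)$ and the $\mu$ are spaced $2\pi/T$ apart, the total contribution to~\eqref{eq:goal} is $O(e^{-c\nu})$.

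\smallskip\noindent\emph{Step 4: the cut.}
Let $x\in\p$ be black with $0<n(x)\le N-2$. Then $\mathcal DK_\mu(x)=\Phi_\mu(x)$ and $\mathcal DK_\mu(x^+)=-e^{-\alpha\mu}\Phi_\mu(x)$. The terms of $x$ and $x^+$ in~\eqref{eq:parts} cancel, except where the derivative falls on $e^{\alpha\mu}$. They leave
\begin{equation}\label{eq:wronskian}
-\alpha\dot\mu\,\big(K_\mu(x)\Phi_{-\mu}(x)-K_{-\mu}(x)\Phi_\mu(x)\big).
\end{equation}
This vanishes for $\mu=0$, so let $\mu\ne0$.

For a white vertex $w\in\p$, let $Y(w)$ be the average of
\[
S(u-v)\,\e_w(u)\,\e_w(v)\,e^{-\mu(u-v)}
\]
over one period of each of the lines $\Re u=0$ and $\Re v=0$. By~\eqref{eq:add},
\begin{equation}\label{eq:star}
S(u-v)f(u-a)f(v-a)=A(u-v)-A(u-a)+A(v-a).
\end{equation}
Apply this with $a=a_+$ and with $a=a_-+\pi$, and compare with~\eqref{eq:Phi}. The bracket in~\eqref{eq:wronskian} is seen to be $Y(w_+)-Y(w_-)$, where $w_-$ and $w_+$ are the vertices before and after $x$ on $\p$. So the sum over $x$ telescopes.

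At the first white vertex of $\p$ we have $Y=1/(2\gamma\sinh\pi\mu)$. If $o$ is white, this is the first formula in~\eqref{eq:fourier}. If $o$ is black, it follows from the second formula and~\eqref{eq:star}, in which $A$ may be replaced by $\tilde A$. At the last white vertex, move the two lines by $\eta/8$ in opposite directions and use $|S|\le1$. This gives $Y=O(T^{-2}e^{-c\nu}e^{-\eta|\mu|/4})$.

Hence, up to $O(e^{-c\nu})$, the cut contributes
\[
\sum_{\mu\ne0}\frac{\alpha\dot\mu\,b_\mu}{2\sinh\pi\mu}=\sum_{\mu>0}\alpha\dot\mu\Big(\coth\frac{\alpha\mu}2-\coth\pi\mu\Big)=\partial_T(C_o-C_o')
\]
to~\eqref{eq:goal}.

\smallskip\noindent\emph{Step 5: the apex.}
The apex occurs in~\eqref{eq:parts} only if it is black, and then only $\mu=0$ contributes. By Lemma~\ref{lem:flux}, $\mathcal DK_0(o)=\alpha/(2\pi\gamma)$. The contribution to~\eqref{eq:goal} is
\[
\gamma\Big(\frac{2\pi}\alpha-1\Big)\partial_T\frac\alpha{2\pi\gamma}=-\Big(1-\frac\alpha{2\pi}\Big)\frac{\dot\gamma}\gamma=\partial_TC'_o .
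\]
This proves~\eqref{eq:goal}.
\end{proof}

The two colors give different functions $C_o$, but these have the same behavior at small mass.

\begin{lemma}\label{lem:eta}
As $T\to\infty$,
\[
\sum_oC_o(T)=-\kappa T+\chi(X)\log2+o(1).
\]
\end{lemma}

\begin{proof}
The modular transformation of Dedekind's eta function gives, as $t\to0$,
\begin{align*}
2\sum_{n\ge1}\log(1-e^{-nt})&=-\frac{\pi^2}{3t}+\log\frac{2\pi}t+O(t),\\
2\sum_{n\ge0}\log(1-e^{-(n+1/2)t})&=-\frac{\pi^2}{3t}+\log2+O(t).
\end{align*}
Take $t=2\pi\alpha/T$ and $t=4\pi^2/T$, and use $\gamma=(1+o(1))T/4\pi$. For either color,
\[
C_o(T)=-\frac T{12}\Big(\frac{2\pi}\alpha-\frac\alpha{2\pi}\Big)+\Big(1-\frac\alpha{2\pi}\Big)\log2+o(1).
\]
Now sum over $o$ and apply the Gauss--Bonnet formula.
\end{proof}

\section{Removing the mass}\label{sec:proof}

Theorem~\ref{thm:massive} applies as soon as the correlation length is a small fixed fraction of the size of $X$. The remaining long distances are governed by the low eigenvalues.

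\subsection{Eigenvalues and periods}
Let $\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $\Delta_X$, and let $\lambda_k^G$ be those of $\m^{-1}\Delta_G$. The two operators have kernels of equal dimension. Let $Q^G$ be the matrix expressing the energy of a discrete harmonic $1$-form in terms of its periods. The next lemma is a standard finite element argument, close to~\cite{BS,Gunther}. We include it for the sake of uniformity and of the white cone points.

\begin{lemma}\label{lem:spec}
We have $\lambda_k,\lambda_k^G\ge ck-C$. For each fixed $k$, uniformly as $\delta\to0$, we have $\lambda_k^G=(1+o(1))\lambda_k$. Likewise $Q^G=(1+o(1))Q$ as quadratic forms.
\end{lemma}

\begin{proof}
Write $\mathcal E$ and $\mathcal E_G$ for the Dirichlet energies. A face of $G$ without a cone point in its interior is a polygon inscribed in a circle of radius $\delta$. Triangulate it by diagonals. Triangulate any other face by coning from its white vertex, to which we assign the mean of the boundary values. All these triangles have bounded shape. Let $\mathcal I\psi$ be the piecewise linear interpolation of a function $\psi$ on $V$.

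In the cotangent formula for an inscribed polygon, the diagonals have weight zero and a side $e$ has weight $\mathsf c_e/2$. So the energy of $\mathcal I\psi$ outside the conical faces is at most $\mathcal E_G(\psi)$, with equality if $\psi$ is constant around each of these faces. Also $\mathcal E(\mathcal I\psi)\le C\mathcal E_G(\psi)$. The norms $\|\mathcal I\psi\|_{L^2}$ and $\|\psi\|_\m$ are comparable, and differ by $O(\delta\,\mathcal E_G(\psi)^{1/2})$.

The min-max principle gives $\lambda_k^G\ge c\lambda_k$. The Poincar\'e inequality on a cover of $X$ by small balls gives $\lambda_k\ge ck-C$. Test functions with disjoint supports bound $\lambda_k$ from above in terms of $k$ and $\eta$.

Next we flatten functions near the cone points. Given a space of dimension $k+1$ in $H^1(X)$, the pigeonhole principle provides a dyadic radius $r\in[\delta^{1/4},\delta^{1/8}]$ with the following property. Every $u$ in the space has at most a fraction $O((k+1)/\log(1/\delta))$ of its energy in the annuli $r\le|x|\le2r$ about the cone points. Near each cone point, replace $u$ by $\bar u+\zeta(u-\bar u)$. Here $\bar u$ is the mean over the annulus, and $\zeta$ is a smooth cutoff rising from $0$ to $1$ across it. Call the result $u^\flat$. By the Poincar\'e inequality, $\mathcal E(u^\flat)$ is at most the energy of $u$ outside the discs of radius $2r$ plus $o(\mathcal E(u))$. Moreover $\|u^\flat-u\|_{L^2}\le Cr\,\mathcal E(u)^{1/2}$.

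Apply this to the span of the first $k+1$ eigenfunctions of $\Delta_X$. Interior elliptic estimates give $|\nabla^2u^\flat|\le C_kr^{-2}\mathcal E(u)^{1/2}$. So the restriction $\psi$ of $u^\flat$ to $V$ satisfies
\[
\|\mathcal I\psi-u^\flat\|_{H^1}\le C_k\,\delta r^{-2}\mathcal E(u)^{1/2}=o(\mathcal E(u)^{1/2}).
\]
Hence $\lambda_k^G\le(1+o(1))\lambda_k$. Applying the flattening instead to the interpolations of the first $k+1$ discrete eigenfunctions gives $\lambda_k\le(1+o(1))\lambda_k^G$.

Both $Q$ and $Q^G$ are minimal energies of multivalued functions with prescribed additive periods. Interpolation, flattening and restriction preserve the periods. Applied to the minimizers, they give the two inequalities between $Q^G$ and $Q$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathsf D=\det\m\cdot\prod_{\lambda_k^G>0}\lambda_k^G$. For a non-trivial bundle, $\mathsf D=P(z)$. For the trivial bundle, $\mathsf D=|X|\,\tau(G)$ by the Matrix-Tree Theorem. We must show that
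\[
\log\mathsf D=\mathcal N(G)+\log\detp\Delta_X+o(1).
\]

Fix a large $s$ and define $T(s)$ by $q=e^{-T}=s\delta^2/16$. Then $\nu\to\sqrt s/2$ as $\delta\to0$. For a function $\phi$ of $s$, write $[\phi]=2\phi(s)-\phi(2s)$. This operation preserves constants and annihilates multiples of $s$. Until the last step $s$ is fixed, and the $o(1)$ terms may depend on it.

Put $M_s=\Delta_G+s\m$. By~\eqref{eq:largeT},
\[
\Delta_{T(s)}=M_s+qB+R ,
\]
where $B$ does not depend on $s$, and as quadratic forms
\[
\pm B\le4\Delta_G,\qquad\pm R\le Cq^2\Delta_G+Cqs\,\m .
\]
Lemma~\ref{lem:spec} gives $\sum_ks/(\lambda_k^G+s)=O(\log(1/\delta))$, and $|V|=O(\delta^{-2})$. Expanding the logarithm to second order, we obtain
\[
\log\det\Delta_{T(s)}=\log\det M_s+q\tr(M_s^{-1}B)+o(1).
\]
Since $M_s^{-1}-M_{2s}^{-1}$ is positive,
\[
\big|\tr\big((M_s^{-1}-M_{2s}^{-1})B\big)\big|\le4\sum_k\frac{s\lambda_k^G}{(\lambda_k^G+s)(\lambda_k^G+2s)}=O(\log(1/\delta)).
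\]
So $[q\tr(M_s^{-1}B)]=o(1)$. Define $\Psi_G$ as in~\eqref{eq:Psi}, using the eigenvalues $\lambda_k^G$. Then
\begin{equation}\label{eq:IR}
[\log\det\Delta_{T(s)}]=\log\mathsf D+\Psi_G(s)+o(1)=\log\mathsf D+\Psi_X(s)+o(1).
\end{equation}
The last equality follows from Lemma~\ref{lem:spec}, because the summand in~\eqref{eq:Psi} is a Lipschitz function of $\log\lambda$ and is at most $s^2/\lambda^2$.

On the other hand, $\sum_e\sin2\theta_e=|X|/\delta^2$. Theorem~\ref{thm:massive}, Lemma~\ref{lem:eta} and~\eqref{eq:Fexp} therefore give
\begin{multline}\label{eq:UV}
[\log\det\Delta_{T(s)}]=\sum_eF_\infty(\theta_e)+\frac{s|X|}{2\pi}\log2+\kappa\log\frac{s\delta^2}{32}\\
+\chi(X)\log2+O(e^{-c\sqrt s})+o(1).
\end{multline}
Compare~\eqref{eq:IR} and~\eqref{eq:UV}, and eliminate $\Psi_X(s)$ by Lemma~\ref{lem:cont}. We find
\[
\log\mathsf D=\sum_eF_\infty(\theta_e)+\kappa\log\frac{\delta^2}{16}+\chi(X)\log2+\log\detp\Delta_X+O(e^{-c\sqrt s})+o(1).
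\]
Letting $\delta\to0$ and then $s\to\infty$ proves the theorem with $F_\infty$ in place of $F$.

It remains to identify $F_\infty$. Apply what we have proved to flat tori carrying the lattice of an acute triangle. Its three half-angles can be any positive numbers with $\theta_1+\theta_2+\theta_3=\pi/2$. By Kenyon's formula, the continuous function $F_\infty-F$ sums to zero over every such triple. It is therefore a multiple of $\theta-\pi/6$. The square lattice shows that it vanishes at $\pi/4$. Hence $F_\infty=F$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:qt} and~\ref{cor:tau}]
By~\cite[Theorem~1.2]{LLY}, $Z_I(G)=\tau(G)\det Q^G_{I,I}$; the matrix $Q^G$ is denoted there by $\Omega L$. Lemma~\ref{lem:spec} gives $\det Q^G_{I,I}=(1+o(1))\det Q_{I,I}$, and Theorem~\ref{thm:main} gives the first formula. For $I=\{g+1,\dots,2g\}$, the Riemann bilinear relations give $Q_{I,I}=(\Im\Pi)^{-1}$, which yields~\eqref{eq:WP}. Substituting the formula of Kokotov and Korotkin proves Corollary~\ref{cor:tau}.
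\end{proof}

\section{Examples}\label{sec:examples}

\subsection*{Example: the pillowcase}
This example tests the constants in~\eqref{eq:N} independently of the proof. Let $\mathsf G$ be Catalan's constant, so that $F(\pi/4)=2\mathsf G/\pi$, and let $\eta_0$ be the value of Dedekind's eta function at $i$. For the $n\times n$ square lattice on a torus, the product of the nonzero eigenvalues is~\cite{DD}
\[
D_n\sim n^2\eta_0^4\,e^{4\mathsf Gn^2/\pi}.
\]
Take $n$ even and divide by a half-turn. The quotient is a sphere with four cone points of angle $\pi$. Its eigenfunctions are the even eigenfunctions of the torus. The nonzero eigenvalues come in pairs of opposite parity, apart from the three eigenvalues $4,4,8$.

If the half-turn is about the center of a face, the cone points are white. Of the three exceptional eigenvalues only $8$ is even, and $\tau(G)=(2/n^2)\sqrt{D_n/2}$. If it is about a vertex, the cone points are black and all three are even. The four fixed vertices then have half the usual mass, and $\tau(G)=(2/n^2)\,2^{-4}\sqrt{128D_n}$. In both cases
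\[
\tau(G)\sim\frac{\sqrt2\,\eta_0^2}n\,e^{2\mathsf Gn^2/\pi}.
\]

In Theorem~\ref{thm:main} we have $|E|=n^2$, $\kappa=1/2$, $\chi(X)=2$ and $|X|=n^2\delta^2$. The determinant of the pillowcase is the square root of that of the torus, so $\detp\Delta_X=\sqrt2\,n\delta\,\eta_0^2$. The theorem predicts
\[
\tau(G)\sim e^{2\mathsf Gn^2/\pi}\cdot\frac\delta4\cdot4\cdot\frac{\sqrt2\,n\delta\,\eta_0^2}{n^2\delta^2},
\]
which agrees with the direct computation.

\subsection*{Example: tilings without periodicity}
Take a square-tiled translation surface and subdivide it into squares of side $\delta$, colored as in Definition~\ref{def:rhombic}. The small squares form closed horizontal and vertical strips. For each strip, rotate all the sides that cross it through a common angle in $[-\pi/8,\pi/8]$. The angles may be chosen independently for different strips. The squares become rhombi and the cone angles do not change. The new surface is uniformly bi-Lipschitz to the old one, so it is $\eta$-regular with $\eta$ independent of $\delta$ and of the choices. Its weights need not be periodic, and its periods vary continuously with the chosen angles.

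Irrational cone angles occur as well, for instance on the subdivided surface of a rhombohedron close to a cube. Theorem~\ref{thm:main} applies to all these surfaces, with the same formula~\eqref{eq:N}.

\end{document}
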